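\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathsf{RR}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Sparse random high-dimensional expanders\\ from equality patterns in words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write a word around a circle, cut it into blocks of $d+1$ letters, and record only which blocks are equal. The $d+1$ ways of placing the cuts give $d+1$ patterns, which we declare to be a face. We prove that, once a fixed list of short words is adjoined, this rule produces high-dimensional expanders of bounded degree.

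We then sample $n$ independent points from a space built out of these patterns and fill in the cliques. For every $k\ge2$ and $\lambda>0$, this gives with high probability a $k$-dimensional two-sided $\lambda$-expander of degree $O(\log n)$. Sampling at a constant rate and conditioning on local events gives bounded degree. The random geometric complexes of Liu, Mohanty, Schramm and Yang have $k=2$, degree $n^\eps$, and link eigenvalue $\frac12-e^{-O(1/\eps)}$.

To our knowledge, every earlier construction of subpolynomial degree with link eigenvalues bounded below $\frac12$ relies on fields or rings. Ours only compares letters. The main tool is a gluing theorem for random permutations of overlapping coordinates, valid in every representation of the symmetric group.
\end{abstract}

\tableofcontents

\section{Introduction}

A graph is an expander if its random walk has a spectral gap. Bounded-degree expanders can be obtained from number theory, from combinatorial recipes, or by choosing a regular graph at random. A \emph{high-dimensional expander} (HDX) must also expand inside the neighborhood of each vertex. If those neighborhoods have second eigenvalue bounded below $\frac12$ and the complex is connected, global expansion follows by Oppenheim's trickling-down theorem \cite{Opp18}.

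Sparse examples of this stronger kind are much harder to find. The known ones of bounded degree come from matrix groups \cite{LSV05,KO18,OP22}, and finding random or combinatorial ones is a well-known problem \cite{Lub18,BDM24}. Liu, Mohanty, Schramm and Yang \cite{LMSY} made progress by sampling points from a sphere and joining nearby pairs. For each $\eps>0$ they obtain $2$-dimensional expanders of degree $n^\eps$ with link eigenvalue $\frac12-e^{-O(1/\eps)}$. Their gap below $\frac12$ disappears as $\eps\to0$, and they ask whether sampling from another space can reach subpolynomial or polylogarithmic degree. A blow-up of an algebraic HDX would meet the letter of that question, so we take its substance to be the following.

\begin{center}
\emph{Can one sample very sparse high-dimensional expanders\\ without starting from an algebraic one?}
\end{center}

We show that one can, in every dimension, with arbitrarily small eigenvalues, and all the way down to bounded degree.

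\subsection{Our results}

Our complexes are finite and pure, with equal weight on the top faces. The \emph{degree} of a vertex is its number of neighbors. The \emph{nontrivial} eigenvalues of a random walk are those that remain after one copy of $1$ is removed.

\begin{definition}[High-dimensional expander]
Let $X$ be a $k$-dimensional complex and $F$ a face with at most $k-1$ vertices, possibly empty. The \emph{link graph} of $F$ gives a pair $u,v\notin F$ weight equal to the number of top faces containing $F\cup\{u,v\}$; vertices of weight zero are omitted. We call $X$ a \emph{one-sided} (\emph{two-sided}) \emph{$\lambda$-expander} if the nontrivial eigenvalues of the random walks on all link graphs are at most $\lambda$ (at most $\lambda$ in absolute value).
\end{definition}

Fix $d\ge2$, an odd integer $q\ge3$, and an alphabet $\Sigma$ of size $m=q^3$. Call the elements of $I=\{0,\dots,d\}$ \emph{colors}. Let $W_r$ be the set of words $w:\Z/(d+1)r\Z\to\Sigma$. The gap between positions $p-1$ and $p$ has color $p \bmod (d+1)$.

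\begin{definition}[Pattern complex]\label{def:pattern}
A \emph{configuration} $\omega$ consists of a word in $W_r$ together with a \emph{deck}, which is an ordered list containing every word of $W_3$ exactly once. Cut all the words of $\omega$ at the gaps of color $i$. The \emph{$i$-pattern} $\pi_i(\omega)$ records which pairs of locations hold equal blocks. Form the complex whose vertices of color $i$ are the $i$-patterns and whose top faces are the sets $\{\pi_0(\omega),\dots,\pi_d(\omega)\}$. The \emph{pattern complex} $X_r$ is a largest connected component of it.
\end{definition}

The deck has constant size, and its job is to rule out degenerate links.

A \emph{pattern graph} is a product of graphs of pattern complexes, each with its colors permuted in some way. Here a vertex of the product is a tuple of vertices of one color, and two tuples are adjacent if they are adjacent in every coordinate. We sample from these graphs exactly as \cite{LMSY} sample from the sphere.

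\begin{definition}[Random restriction \cite{LMSY}]
For a regular graph $Y$, a graph $\mathbf G\sim\RR_n(Y)$ is obtained by drawing $n$ independent uniform vertices of $Y$ and joining two draws when they are adjacent in $Y$. The \emph{$k$-complex} of a graph is the complex generated by its $(k+1)$-cliques.
\end{definition}

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\lambda\in(0,1)$ there is a constant $C$ such that, for every large $n$, some explicit pattern graph $Y$ has the following property. With probability at least $1-n^{-2}$, the $k$-complex of $\mathbf G\sim\RR_n(Y)$ is a two-sided $\lambda$-expander on all $n$ vertices, with maximum degree at most $C\log n$.

If degree $(\log n)^C$ is allowed, then $Y$ can be taken to have at least $n\log n$ vertices.
\end{theorem}

Compared with the main theorem of \cite{LMSY}, the dimension goes from $2$ to any $k$, the link eigenvalue from just under $\frac12$ to any $\lambda$, and the degree from $n^\eps$ to $O(\log n)$. In the first part of Theorem~\ref{thm:main} the sample covers $Y$ many times over. In the second it misses almost all of $Y$.

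At constant degree, independent sampling leaves some isolated vertices. Conditioning removes this obstacle. For $\xi:V(Y)\to\Z_{\ge0}$, let $Y[\xi]$ be the graph with $\xi_v$ copies of each vertex $v$, in which copies are adjacent when their originals are.

\begin{theorem}\label{thm:bounded}
For every $k\ge2$, $\lambda\in(0,1)$ and $\rho\in(0,1]$ there is an infinite family of pattern graphs $Y$ of the same degree with the following property. Let the $\xi_v$ be independent $\mathrm{Poisson}(\rho)$ variables, and condition on one explicit event in the neighborhood of each vertex (Definition~\ref{def:good}). Then the $k$-complex of $Y[\xi]$ is a two-sided $\lambda$-expander of bounded degree on $n$ vertices, where $\frac12\rho|V(Y)|\le n\le\frac32\rho|V(Y)|$. Each outcome $\xi$ has probability at most $e^{-n/3}$, and an outcome can be found in expected polynomial time.
\end{theorem}

Both theorems rest on the expansion of the pattern complex itself.

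\begin{theorem}\label{thm:pattern}
Let $d\ge2$ and $\lambda\in(0,1)$, and let $q$ be a sufficiently large odd integer. For every $r\ge1$, the complex $X_r$ is a $d$-dimensional clique complex and a one-sided $\lambda$-expander. It has $\Theta_{d,q}(m^{(d+1)r})$ vertices, each lying in at most $(m^{d+1})!$ top faces.
\end{theorem}

\subsection{Gluing random permutations}

The links of $X_r$ expand because of a fact about permutations of a product set. View $\Sym(A\times B)$ and $\Sym(B\times C)$ as subgroups of $\Sym(A\times B\times C)$, each leaving the remaining coordinate alone. For a finite group $K$ acting unitarily on a space, let $P_K=\E_{g\in K}g$ be the projection onto its fixed vectors.

\begin{theorem}\label{thm:glue}
Let $q\ge3$. Suppose that $|A|,|C|\ge3$ are odd and that $|B|$ is a positive multiple of $q^3$. In every unitary representation of $\Sym(A\times B\times C)$,
\[
\norm{P_{\Sym(A\times B)}P_{\Sym(B\times C)}-P_{\Sym(A\times B\times C)}}
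\le 7q^{-1/4}\,\lceil\log_2 (q|A|)\rceil\,\lceil\log_2 (q|C|)\rceil .
\]
\end{theorem}

So two overlapping random permutations act, in operator norm, almost like one random permutation of the whole set. We need this in the regular representation, which amounts to following all points of the set at once.

\subsection{Related work}

\noindent\textbf{Distributions over high-dimensional expanders.}
The closest work is \cite{LMSY}, from which we take the framework of random restrictions. Fernandez and Zhu \cite{FZ26} have since sharpened its spectral bounds for graphs on the sphere. Dikstein, Liu and Wigderson \cite{DLW25} introduced Johnson complexes and random subcomplexes of them, which also have polynomial degree. The product constructions of \cite{LMY20,Gol21} have bounded degree, but their links stop at the threshold where trickling down gives nothing. Local lifts \cite{BDM24} control the degrees of high-dimensional faces but not of vertices. The random covers of \cite{Dik23} start from algebraic complexes.

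\medskip
\noindent\textbf{Explicit constructions.}
Bounded-degree $\lambda$-expanders are known from Ramanujan complexes \cite{LSV05} and from coset complexes of matrix groups \cite{KO18,OP22}. Subpolynomial degree is also reached using low-rank matrices \cite{Gol23,DLW25} and flags of subspaces \cite{HR26}, and Mao \cite{Mao26} obtains abelian Cayley complexes of polylogarithmic degree from algebraic curves. All of these use arithmetic in a field or ring.

Our construction owes its outline to Kaufman and Oppenheim \cite{KO18}: finite groups are arranged in a cycle so that every proper subfamily generates a group of bounded size. We replace their linear maps by arbitrary relabelings of blocks. Deriving expansion from angles between subgroups goes back to \cite{DJ02,EJ10}. The product over all orderings of the colors is modeled on the symmetrization of Friedgut and Iluz \cite{FI20}.

\medskip
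\noindent\textbf{Random permutations and circuits.}
Kassabov \cite{Kas07} built expanders on symmetric groups from permutations of the lines of a grid, and Caprace and Kassabov \cite{CK22} built them from polynomial maps. Overlap theorems in the spirit of Theorem~\ref{thm:glue} are due to He and O'Donnell \cite{HO24} and to Chen et al.\ \cite{CHH24}. These follow a limited number of points and do not cover the regular representation. For unitary circuits, Baer and Haah \cite{BH26} prove a constant spectral gap in all representations.

\subsection{Discussion and open questions}

\paragraph{How combinatorial is the construction?}
Definition~\ref{def:pattern} mentions only words and equality. The analysis does use groups, since the links turn out to be coset complexes of symmetric groups. It needs only basic character theory and the fact that alternating groups have no small representations.

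\paragraph{Is there a model with no host?}
As on the sphere, the large-scale geometry of our samples comes from a deterministic host space. We do not obtain an analogue of the random regular graph, in which that geometry is itself random. Also, the probability bound in Theorem~\ref{thm:bounded} concerns the random multiset $\xi$ and not its isomorphism class.

\paragraph{Smaller constants and other notions of expansion.}
Our degrees depend on $k$ and $\lambda$ far worse than those of the algebraic constructions. It would be useful to replace the full symmetric groups by smaller families of relabelings. We also do not know whether pattern complexes are cosystolic expanders.

\subsection{Overview of the proof}

\paragraph{Bounded degree.}
An $i$-pattern determines a configuration up to renaming the $m^{d+1}$ possible blocks. The number of renamings does not depend on the length of the word, so degrees are bounded. Alternating renamings at different offsets can rewrite almost any word into almost any other, so the complex is large.

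\paragraph{Link expansion.}
Inside a link, two further colors cut some block into pieces $A,B,C$. Keeping one of the two patterns fixed allows renamings of $A\times B$, and keeping the other fixed allows renamings of $B\times C$. Theorem~\ref{thm:glue} therefore bounds the eigenvalues of the link, and the long word plays no part.

\paragraph{Gluing.}
We first enlarge the two subgroups at small cost. If one permutation is chosen according to a coordinate that the other one scrambles, then it may as well be chosen independently at every point. The reason is that one tensor factor cannot form invariant vectors with two disjoint sets of partners at once, a form of monogamy of entanglement. Two applications replace our subgroups by products of alternating groups on the parts of two partitions. We then merge parts in pairs, and a trace computation controls each merge.

\paragraph{Restriction.}
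Links are multipartite, so the two sides of each bipartite piece are sampled independently. Two applications of a matrix Chernoff bound show that the piece still expands. Taking $d$ much larger than $k$ makes the negative eigenvalues small as well.

\subsection*{Organization}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:glue} proves Theorem~\ref{thm:glue}, and Section~\ref{sec:links} proves Theorem~\ref{thm:pattern}. Section~\ref{sec:restrict} analyzes random restrictions, and Section~\ref{sec:wrap} proves Theorems~\ref{thm:main} and~\ref{thm:bounded}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Matrix norms are operator norms, and $J$ is an all-ones matrix. We write $M\approx_\delta M'$ for $\norm{M-M'}\le\delta$.

\subsection{Linear algebra}

The norm of a self-adjoint block matrix is at most the largest row sum of the norms of its blocks. For orthogonal projections $P_1,\dots,P_q$, the operator $\sum_aP_a$ has the same norm as the block matrix $(P_aP_b)_{a,b}$. Hence
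\begin{equation}\label{eq:proj}
\Big\lVert\sum_aP_a\Big\rVert\le\max_a\sum_b\norm{P_aP_b}.
\end{equation}

\begin{fact}\label{fact:rankone}
If a graph has adjacency matrix $A$ and minimum degree $\delta>0$, then for any $p\ge0$ the nontrivial eigenvalues of its random walk are at most $\norm{A-pJ}/\delta$ in absolute value.
\end{fact}
\begin{proof}
With $D$ the degree matrix, $D^{-1/2}AD^{-1/2}$ is the sum of $D^{-1/2}(A-pJ)D^{-1/2}$ and a positive semidefinite matrix of rank at most one. Apply interlacing.
\end{proof}

\begin{theorem}[Trickling down \cite{Opp18}]\label{thm:trickle}
Let $X$ be a connected pure complex of dimension at least $2$. If the nontrivial eigenvalues of the link graphs of all its vertices lie in $[-a,b]$, where $a\ge0$ and $0\le b<1$, then those of the link graph of $\emptyset$ lie in $[-\frac a{1+a},\frac b{1-b}]$.
\end{theorem}

\subsection{Averaging over subgroups}

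For subgroups $K,K'$ of a finite group $G$, let $\theta(K,K';G)$ be the maximum of $\norm{P_KP_{K'}}$ over the nontrivial irreducible representations of $G$, or $0$ if $G$ is trivial. Then $\norm{P_KP_{K'}-P_G}\le\theta(K,K';G)$ in every unitary representation, with equality in the regular one.

The quantity $\theta$ is symmetric in $K$ and $K'$. It does not increase when they are enlarged, and it vanishes if either equals $G$. If $\theta<1$, then $K$ and $K'$ generate $G$. Irreducible representations of a direct product are tensor products, so
\begin{equation}\label{eq:tensor}
\theta\Big(\prod_\beta K_\beta,\prod_\beta K'_\beta;\prod_\beta G_\beta\Big)\le\max_\beta\theta(K_\beta,K'_\beta;G_\beta).
\end{equation}

\begin{fact}[{See \cite[\S2.5]{JK81}}]\label{fact:alt}
For $N\ge6$, every nontrivial irreducible representation of $\Alt(N)$ has dimension at least $N-1$.
\end{fact}

The next bound is the multiplicity trick of Sarnak--Xue and Gowers \cite{SX91,Gow08}.

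\begin{fact}\label{fact:trace}
If $K,K'\le G=\Alt(N)$ and $N\ge6$, then $\theta(K,K';G)^2\le \dfrac{|G|}{|KK'|\,(N-1)}$.
\end{fact}
\begin{proof}
The operator $P_KP_{K'}$ averages uniformly over the set $KK'$, so in the regular representation its squared Hilbert--Schmidt norm is $|G|/|KK'|$. Each nontrivial irreducible representation occurs there at least $N-1$ times.
\end{proof}

\subsection{Probability}

A Poisson variable of mean $\nu$ lies outside $[\nu/2,3\nu/2]$ with probability at most $2e^{-\nu/10}$.

\begin{lemma}[Matrix Chernoff bound]\label{lem:chernoff}
Let $Z_x$ be finitely many positive semidefinite $M\times M$ matrices of norm at most $R$, and let the $\xi_x$ be independent $\mathrm{Poisson}(\rho)$ variables. For $u>0$, with probability at least $1-Me^{-u}$,
\[
\Big\lVert\sum_x\xi_xZ_x\Big\rVert\le2\rho\Big\lVert\sum_xZ_x\Big\rVert+Ru .
\]
\end{lemma}
\begin{proof}
Tropp's master bound \cite[Theorem 3.6]{Tro12} says that independent self-adjoint matrices $Q_x$ satisfy $\Pr[\lambda_{\max}(\sum Q_x)\ge t]\le e^{-t}\,\mathrm{tr}\exp(\sum\log\E e^{Q_x})$. Take $Q_x=\xi_xZ_x/R$, for which $\log\E e^{Q_x}=\rho(e^{Z_x/R}-\mathrm{Id})\preceq2\rho Z_x/R$.
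\end{proof}

\begin{theorem}[Local lemma; see \cite{MT10}]\label{thm:lll}
Consider $N$ events determined by independent variables, each sharing variables with at most $D$ others. If each has probability at most $x(1-x)^D$, where $0<x<1$, then none occurs with probability at least $(1-x)^N$. Repeatedly resampling the variables of an event that occurs finds such an outcome in at most $Nx/(1-x)$ expected steps.
\end{theorem}

\section{Gluing overlapping permutations}\label{sec:glue}

In this section we prove Theorem~\ref{thm:glue}. Suppose that $T$ and $Q$ are disjoint groups of coordinates of a product set. Write $\Alt(T\mid Q)\cong\Alt(T)^Q$ for the group of maps that apply an even permutation to the $T$-coordinates, chosen according to the value of the $Q$-coordinates, and change nothing else. We think of $T$ as the target and $Q$ as the control.

\subsection{Adding a control}

\begin{lemma}\label{lem:control}
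Let $|Q|=q\ge3$ and $|T|>q^2$. On $R\times Q\times T$ consider
\[
K=\Alt(Q\mid R),\qquad L=\Alt(T\mid Q),\qquad L^+=\Alt(T\mid R\times Q).
\]
In every unitary representation of $\Sym(R\times Q\times T)$ we have $\norm{P_KP_L-P_KP_{L^+}}\le\sqrt{2/q}$.
\end{lemma}

\begin{proof}
Since $L\le L^+$, the operator $Z=P_L-P_{L^+}$ is an orthogonal projection. Since $K$ normalizes $L^+$,
\[
\norm{P_KZ}^2=\norm{P_KZP_K}=\Big\lVert P_K\Big(\E_{\sigma\in K}\sigma Z\sigma^{-1}\Big)P_K\Big\rVert
\le\Big\lVert\E_{\sigma\in K}P_{\sigma L\sigma^{-1}}-P_{L^+}\Big\rVert .
\]
The last operator lies in the group algebra of $L^+$ and vanishes on the trivial representation. So it is enough to show that $\norm{\E_\sigma P_{\sigma L\sigma^{-1}}}\le2/q$ on each nontrivial irreducible representation $V$ of $L^+$.

Call the elements of $R\times Q$ \emph{cells}. Then $V=\bigotimes_cV_c$, with one irreducible representation of $\Alt(T)$ for each cell. Choose a cell $c_0=(x_0,y_0)$ for which $V_{c_0}$ is nontrivial. Its dimension $D$ is at least $q^2$, by Fact~\ref{fact:alt}.

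A \emph{transversal} is the graph of a function $R\to Q$. For a transversal $\tau$, let $P_\tau$ average over applying one common $h\in\Alt(T)$ in all cells of $\tau$. If $\sigma=(\sigma_x)_{x\in R}$, then $\sigma L\sigma^{-1}$ is the product of these diagonal subgroups over the transversals $\{(x,\sigma_x(y)):x\in R\}$, for $y\in Q$. Hence $P_{\sigma L\sigma^{-1}}\preceq P_\tau$, where $\tau$ is the one containing $c_0$. For uniform $\sigma$, this $\tau$ is a uniform transversal through $c_0$. It remains to show that $\norm{\E_\tau P_\tau}\le2/q$.

Suppose that $\tau\cap\tau'=\{c_0\}$. Let $\phi,\psi,\psi'$ be the representations of $\Alt(T)$ on $V_{c_0}$, on the other cells of $\tau$, and on the other cells of $\tau'$. Omitting the remaining cells,
\[
P_\tau=\E_g\phi(g)\otimes\psi(g)\otimes1,\qquad P_{\tau'}=\E_h\phi(h)\otimes1\otimes\psi'(h).
\]
The projection $P_\tau$ absorbs $\phi(g)\otimes\psi(g)\otimes1$ on either side. Therefore
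\[
P_\tau P_{\tau'}P_\tau=P_\tau\Big(\E_h\E_g\phi(ghg^{-1})\otimes1\otimes\psi'(h)\Big)P_\tau .
\]
By Schur's lemma, $\E_g\phi(ghg^{-1})$ is the scalar $\chi(h)/D$, where $\chi$ is the character of $\phi$. Since $\E_h|\chi(h)|^2=1$, we get $\norm{P_{\tau'}P_\tau}^2\le1/D$, and so $\norm{P_{\tau'}P_\tau}\le1/q$.

Finally, choose an independent uniform ordering of $Q$ for each $x\ne x_0$. Let $\tau_a$ pass through $c_0$ and through the $a$th element of each ordering. Each of $\tau_1,\dots,\tau_q$ is a uniform transversal through $c_0$, and any two meet only in $c_0$. By \eqref{eq:proj}, $\norm{\sum_aP_{\tau_a}}\le2$. Dividing by $q$ and taking expectations finishes the proof.
\end{proof}

\subsection{Merging two partitions}

\begin{lemma}\label{lem:merge}
Let $U=A\times B\times C$ with $|B|\ge2$, and put $s=\lceil\log_2|A|\rceil$ and $t=\lceil\log_2|C|\rceil$. Then
\[
\theta\big(\Alt(A\times B\mid C),\,\Alt(B\times C\mid A);\,\Alt(U)\big)\le6st\,|B|^{-1/4}.
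\]
\end{lemma}

\begin{proof}
Let $\delta=6|B|^{-1/4}$. We treat a single merge first and then iterate.

\medskip
\noindent\textbf{One merge.}
Consider a set $(A_1\sqcup A_2)\times B\times(C_1\sqcup C_2)$ of size $N$, with all $A_x$ and $C_y$ nonempty, so that $N\ge4|B|\ge8$. It splits into two rows according to $x$ and into two columns according to $y$. The four intersections have sizes $e_{xy}=|A_x||B||C_y|$, and $e_{11}e_{22}=e_{12}e_{21}$. Let $K$ and $K'$ be the products of the alternating groups on the rows and on the columns, and let $\hat K,\hat K'$ be the corresponding products of symmetric groups. We claim that $\theta(K,K';\Alt(N))\le\delta$.

For uniform $g\in\Sym(N)$, let $H$ be the size of the intersection of the first row with the image under $g$ of the first column. Then $g\in\hat K\hat K'$ exactly when $H=e_{11}$. The variable $H$ is hypergeometric, with mean $e_{11}$ and variance at most $N/4$. Its mean is also its mode, since
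\[
\frac{\Pr[H=e_{11}+h+1]}{\Pr[H=e_{11}+h]}=\frac{(e_{12}-h)(e_{21}-h)}{(e_{11}+h+1)(e_{22}+h+1)}
\]
is less than $1$ for $h\ge0$ and greater than $1$ for $h<0$. By Chebyshev's inequality, at least $\frac34$ of the mass lies on at most $3\sqrt N$ values. Hence $|\hat K\hat K'|\ge N!/(4\sqrt N)$. Also $|KK'|\ge|K||K'|/|\hat K\cap\hat K'|=|\hat K\hat K'|/16$. Fact~\ref{fact:trace} now gives
\[
\theta(K,K';\Alt(N))^2\le\frac{32\sqrt N}{N-1}\le\frac{64}{\sqrt N}\le\frac{32}{\sqrt{|B|}}\le\delta^2 .
\]

\noindent\textbf{Iterating.}
Choose partitions $\alpha_0,\dots,\alpha_s$ of $A$, running from singletons to $\{A\}$, each obtained from the previous one by merging disjoint pairs of parts. Choose $\gamma_0,\dots,\gamma_t$ for $C$ in the same way. Let $P_{i,j}$ be the projection for the group
\[
H_{i,j}=\prod_{A'\in\alpha_i,\ C'\in\gamma_j}\Alt(A'\times B\times C').
\]
These groups increase with $i$ and with $j$. In each factor of $H_{i+1,j+1}$, either the factors of $H_{i+1,j}$ and $H_{i,j+1}$ are as in a single merge, or one of them is the whole factor. So \eqref{eq:tensor} gives $P_{i+1,j}P_{i,j+1}\approx_\delta P_{i+1,j+1}$.

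We telescope, as in the martingale method \cite{Nac96}. For $j<t$,
\[
P_{i+1,j}P_{i,t}=P_{i+1,j}P_{i,j+1}P_{i,t}\approx_\delta P_{i+1,j+1}P_{i,t}.
\]
Summing over $j$ gives $P_{i+1,0}P_{i,t}\approx_{t\delta}P_{i+1,t}$. Multiplying on the left by $P_{s,0}$ gives $P_{s,0}P_{i,t}\approx_{t\delta}P_{s,0}P_{i+1,t}$. Summing over $i$ gives $P_{s,0}P_{0,t}\approx_{st\delta}P_{s,t}$, which is the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Write $B=B_1\times B_2\times B_3$ with $|B_1|=|B_2|=q$ and $|B_3|\ge q$. Let $U=A\times B\times C$, $K_1=\Sym(A\times B)$ and $K_2=\Sym(B\times C)$, and define
\[
H=\Alt(B_2\times B_3\times C\mid A\times B_1),\qquad H'=\Alt(A\times B_1\times B_3\mid B_2\times C).
\]
We use repeatedly that $P_K$ absorbs the projection of any subgroup of $K$. Let $\eta=\sqrt{2/q}$.

First, $K_1$ contains $\Alt(B_1\mid A)$ and $K_2$ contains $\Alt(B_2\times B_3\times C\mid B_1)$. Lemma~\ref{lem:control} with $R=A$ and $Q=B_1$ gives
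\[
P_{K_1}P_{K_2}\approx_\eta P_{K_1}P_HP_{K_2}.
\]
Second, $H$ contains $\Alt(B_2\mid C)$ and $K_1$ contains $\Alt(A\times B_1\times B_3\mid B_2)$. Lemma~\ref{lem:control} with $R=C$ and $Q=B_2$ gives, after taking adjoints,
\[
P_{K_1}P_H\approx_\eta P_{K_1}P_{H'}P_H .
\]
Third, Lemma~\ref{lem:merge} for $U=(A\times B_1)\times B_3\times(B_2\times C)$ gives $P_{H'}P_H\approx_{\eta'}P_{\Alt(U)}$, where
\[
\eta'=6q^{-1/4}\lceil\log_2(q|A|)\rceil\lceil\log_2(q|C|)\rceil .
\]
Together these show that $P_{K_1}P_{K_2}\approx_{2\eta+\eta'}P_{K_1}P_{\Alt(U)}P_{K_2}$. A transposition of $A\times B$ acts on $U$ as $|C|$ transpositions, and $|C|$ is odd. So $K_1$ contains an odd permutation, and the right side equals $P_{\Sym(U)}$. Finally, $2\eta\le\eta'/6$.
\end{proof}

\section{The links of the pattern complex}\label{sec:links}

In this section we prove Theorem~\ref{thm:pattern}. For a nonempty $S\subseteq I$, an \emph{$S$-block} is one of the pieces obtained by cutting a word at all gaps with colors in $S$. Its \emph{type} is the color of the gap at which it starts. If the blocks of type $i$ have length $\ell_i$, let
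\[
G_S=\prod_{i\in S}\Sym(\Sigma^{\ell_i}).
\]
This group acts on every $W_r$ by applying its $i$th factor to all blocks of type $i$ at once. It therefore acts on configurations, word by word. The action on $W_3$ is faithful, so the deck makes the action on configurations free. For $S\subseteq S'$ we regard $G_{S'}$ as a subgroup of $G_S$. We write $G_i$ for $G_{\{i\}}$ and $S+i$ for $S\cup\{i\}$.

\subsection{Faces are orbits}

\begin{lemma}\label{lem:orbits}
We have $\pi_i(\omega)=\pi_i(\omega')$ for all $i\in S$ if and only if $\omega'\in G_S\omega$.
\end{lemma}

\begin{proof}
Two configurations have the same $i$-pattern exactly when one is obtained from the other by a bijective renaming of blocks. This proves the case $|S|=1$, and it proves the ``if'' direction in general.

For the converse, by induction it suffices to show that if $a\omega=c\omega$ with $a\in G_S$, $c\in G_j$ and $j\notin S$, then $a\in G_{S+j}$. The deck shows that $a$ and $c$ are the same permutation of $W_3$. Each output letter of this permutation is a function of the input in its $S$-block, and also a function of the input in its $\{j\}$-block. So it is a function of the input in their intersection, which is its $(S+j)$-block. Thus the factor of $a$ that straddles the gaps of color $j$ acts separately on the two sides, as required.
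\end{proof}

Let $\Gamma$ be the permutation group of the configurations generated by $G_0,\dots,G_d$. By Lemma~\ref{lem:orbits}, the connected components in Definition~\ref{def:pattern} correspond to the orbits of $\Gamma$. Let $\Omega$ be the orbit that gives $X_r$. The faces of $X_r$ with color set $S$ are then the $G_S$-orbits in $\Omega$, each of size $|G_S|$.

Define
\[
\eps_q=7q^{-1/4}\lceil3d\log_2q\rceil^2,
\]
which tends to $0$ as $q\to\infty$ with $d$ fixed. For a biregular bipartite graph, we normalize the singular values of the biadjacency matrix so that the largest is $1$.

\begin{lemma}\label{lem:links}
Let $F$ be a face of $X_r$ with color set $S\ne\emptyset$. For $i\notin S$, the link of $F$ has $|G_S|/|G_{S+i}|$ vertices of color $i$. For distinct $i,j\notin S$, the bipartite graph between colors $i$ and $j$ in the link is biregular and has second singular value at most $\eps_q$.

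If $\eps_q<1$, then the bipartite graph between any two colors of $X_r$ is biregular and connected.
\end{lemma}

\begin{proof}
The configurations containing $F$ form a free $G_S$-orbit, which we identify with $G_S$. The vertices of colors $i$ and $j$ in the link are the cosets of $G_{S+i}$ and $G_{S+j}$, and the edges between them are the cosets of $G_{S+i+j}$. This gives the count and biregularity. A step of the bipartite walk averages over a coset, so the second singular value is $\theta(G_{S+i},G_{S+j};G_S)$.

If $i$ and $j$ cut $S$-blocks of different types, this is $0$ by \eqref{eq:tensor}. Otherwise they cut one type of block into three nonempty runs of letters, with sets of values $A,B,C$. On that block, one subgroup contains $\Sym(A\times B)$ and the other contains $\Sym(B\times C)$. On every other block both are the whole factor. The sizes of $A,B,C$ are powers of $q^3$ between $q^3$ and $q^{3(d-1)}$, so \eqref{eq:tensor} and Theorem~\ref{thm:glue} give the bound $\eps_q$.

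For the last statement, biregularity again follows from counting orbits. If $l\notin\{i,j\}$, the case $S=\{l\}$ shows that $G_l$ is generated by $G_{\{l,i\}}\le G_i$ and $G_{\{l,j\}}\le G_j$. So $G_i$ and $G_j$ generate $\Gamma$, which is transitive on $\Omega$.
\end{proof}

\subsection{Cliques are faces}

\begin{lemma}\label{lem:clique}
Every clique in the graph of $X_r$ is a face.
\end{lemma}

\begin{proof}
We induct on the size of the clique. Write a clique of size at least $3$ as $F\cup\{v_j,v_l\}$, where $F$ has color set $S$ and $v_j,v_l$ have colors $j,l$. By induction, there are configurations $\omega$ containing $F\cup\{v_j\}$ and $a\omega$ containing $F\cup\{v_l\}$, with $a\in G_S$. It suffices to write
\[
a=a_1a_2\quad\text{with}\quad a_1\in G_{S+l},\ a_2\in G_{S+j},
\]
because then $a_2\omega=a_1^{-1}(a\omega)$ contains the whole clique.

If $j$ and $l$ cut $S$-blocks of different types, every element of $G_S$ factors in this way. So suppose that they cut the same type, and name them so that $j$ comes first. The factors of $a$ on the other types lie in $G_{S+j+l}$. Absorbing them into $\omega$, we may assume that they are trivial.

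Since $v_j$ and $v_l$ are adjacent, there are $c\in G_j$ and $b\in G_l$ with $c\omega=ba\omega$. By the deck, $c=ba$ on $W_3$. Write $w\in W_3$ as $(x_t,y_t,z_t,u_t)_{t\in\Z/3\Z}$. Here $(x_t,y_t,z_t)$ is an $S$-block of the type in question, cut at $j$ and at $l$, and $u_t$ is the possibly empty remainder. The three maps act on the following blocks:
\[
a:\ (x_t,y_t,z_t),\qquad c:\ (y_t,z_t,u_t,x_{t+1}),\qquad b:\ (z_t,u_t,x_{t+1},y_{t+1}).
\]
Put $w'=aw$ and $w''=cw=bw'$. Hold the input pieces $u_t$ fixed and let the others vary.
\begin{enumerate}
\item The piece $z_0'$ is a function of $(x_0,y_0,z_0)$. Since $w'=b^{-1}cw$, it is also a function of $(y_0,z_0,x_1,y_1,z_1,x_2)$. Hence it is a function of $(y_0,z_0)$.
\item The piece $y_0''$ is a function of $(y_0,z_0,x_1)$. Since $w''=baw$, it is also a function of $(x_2,y_2,z_2,x_0,y_0,z_0)$. Hence it is a function of $(y_0,z_0)$.
\item Since $w'=b^{-1}w''$, the pair $(x_0',y_0')$ is a function of $(z_2'',u_2'',x_0'',y_0'')$. The first three of these are functions of $(y_2,z_2,x_0)$. So once the input pieces with indices $1$ and $2$ are also fixed, $(x_0',y_0')$ is a function of $(x_0,y_0'')$.
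\end{enumerate}
Thus $a$ acts on a block as the composition
\[
(x_0,y_0,z_0)\longmapsto(x_0,y_0'',z_0')\longmapsto(x_0',y_0',z_0'),
\]
where the first map involves only the last two pieces and the second only the first two. Both are bijections because $a$ is. They are the required $a_2$ and $a_1$.
\end{proof}

\subsection{The size of the complex}

\begin{lemma}\label{lem:size}
We have $\frac12|W_r|\le|\Omega|\le|W_3|!\,|W_r|$.
\end{lemma}

\begin{proof}
The upper bound counts all configurations. For the lower bound, it suffices to find a $\Gamma$-orbit in $W_r$ that contains at least half of the words.

Split $w\in W_r$ into \emph{tracks} $w_i(x)=w((d+1)x+i)$, for $i\in I$ and $x\in\Z/r\Z$. Call a track \emph{primitive} if no nontrivial rotation fixes it. At most $\sum_{1\le e\le r/2}m^e\le m^r/2$ tracks are not primitive. We show that all words having a primitive track lie in one orbit.

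The group $G_0$ can permute the tracks arbitrarily, and $G_1$ can exchange $w_1(x)$ with $w_0(x+1)$ for all $x$. Following that exchange by a swap of tracks $0$ and $1$ rotates these two tracks by one step in opposite directions. Hence $\Gamma$ can do the same to any two tracks.

Fix distinct tracks $i,j$, a letter $y$, and $g\in\Alt(\Sigma)$. Some element of $G_0$ applies $g$ to $w_j(x)$ at exactly those $x$ with $w_i(x)=y$. Conjugate it by opposite rotations of track $i$ and a third track, which exists since $d\ge2$. For any $h$, this gives an element that applies $g$ to $w_j(x)$ at exactly those $x$ with $w_i(x+h)=y$, and changes nothing else.

Now consider words whose track $i$ equals a given primitive $z$. Call $E\subseteq\Z/r\Z$ \emph{available} if, for every $g\in\Alt(\Sigma)$, some element of $\Gamma$ acts on these words by applying $g$ to track $j$ on $E$ and changing nothing else. The commutator of $g$ on $E$ and $g'$ on $E'$ is $[g,g']$ on $E\cap E'$, as in \cite{Bar89}. Since $\Alt(\Sigma)$ is generated by commutators, available sets are closed under intersection. For each $x_0$, the sets $\{x:z(x+h)=z(x_0+h)\}$ are available, and by primitivity their intersection over $h$ is $\{x_0\}$.

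So one primitive track lets us rewrite every other track at will. Given a word with primitive track $i$, set another track to a fixed primitive $z_*$, and then use that track to set all the rest to $z_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
The complex has $(d+1)|\Omega|/|G_0|$ vertices, each in $|G_0|/|G_I|$ top faces. So Lemmas~\ref{lem:clique} and~\ref{lem:size} give everything except expansion.

Consider the link graph of a nonempty face that misses $t\ge2$ colors. Its random walk picks one of the $t-1$ other colors uniformly and takes a step in the corresponding bipartite graph. On functions that are constant on each color, the eigenvalues are $1$ and $-1/(t-1)$. On their orthogonal complement, the norm is at most $\eps_q$ by Lemma~\ref{lem:links}. Theorem~\ref{thm:trickle} then gives the bound $\eps_q/(1-\eps_q)$ for the empty face. This is at most $\lambda$ for large $q$.
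\end{proof}

\section{The second eigenvalue of random restrictions}\label{sec:restrict}

\subsection{Balanced hosts}

We first make all colors play the same role. For a clique $F$ in a colored graph, let $N_i(F)$ be its set of common neighbors of color $i$.

\begin{definition}
A graph $Y$, properly colored by $I$, is an \emph{$\eps$-host} with parameters $M_1\ge\dots\ge M_d\ge3$ if the following hold.
\begin{enumerate}
\item For every clique $F$ of size $1\le s\le d$ and every color $i$ missing from $F$, we have $|N_i(F)|=M_s$.
\item For every nonempty clique $F$ and distinct missing colors $i,j$, the bipartite graph between $N_i(F)$ and $N_j(F)$ has second singular value at most $\eps$.
\item The bipartite graph between any two color classes is connected.
\end{enumerate}
\end{definition}

A host is regular of degree $\Delta=dM_1$. For $|F|=s$, the graph in (2) is $M_{s+1}$-regular. Its biadjacency matrix $A_{ij}$ therefore satisfies
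\[
\norm{A_{ij}-p_sJ}\le\eps M_{s+1},\qquad\text{where } p_s=M_{s+1}/M_s .
\]
Under products of colored graphs, the numbers of common neighbors multiply and the biadjacency matrices are tensored. A biregular bipartite graph is connected exactly when its second singular value is below $1$. So products preserve (2) and (3) for biregular graphs, and a product of $\eps$-hosts is an $\eps$-host.

Let $Y_r$ be the product of $(d+1)!$ copies of the graph of $X_r$, one for each permutation of the colors.

\begin{lemma}\label{lem:host}
If $\eps_q\le\eps<1$, then $Y_r$ is an $\eps$-host whose parameters do not depend on $r$. The ratio $|V(Y_{r+1})|/|V(Y_r)|$ is bounded independently of $r$, and $|V(Y_r)|\to\infty$. For fixed $d$, we have $M_d/\log\Delta\to\infty$ as $q\to\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:clique}, the common neighbors of a clique in $X_r$ span the graph of its link. So Lemma~\ref{lem:links} gives (2) and (3). It also shows that a clique with color set $S$ in $Y_r$ has
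\[
|N_i(F)|=\prod_{\sigma\in\Sym(I)}\frac{|G_{\sigma(S)}|}{|G_{\sigma(S+i)}|},
\]
which depends only on $|S|$. These numbers do not increase with $|S|$, because enlarging a clique shrinks its common neighborhood. The statements about size follow from Lemma~\ref{lem:size}. Finally, $M_d\ge(m^2)!/(m!)^2$ grows faster than any power of $m$, whereas $\log M_1\le(d+1)!\log((m^{d+1})!)$ is at most polynomial in $m$.
\end{proof}

\subsection{A local condition for expansion}

Fix an $\eps$-host $Y$, an integer $2\le k\le d$, and $\rho>0$.

\begin{definition}\label{def:good}
Let $\xi:V(Y)\to\Z_{\ge0}$. For a clique $F$ of $Y$ of size $1\le s\le k$, let $\Xi_i$ be the diagonal matrix of the values of $\xi$ on $N_i(F)$. Call $F$ \emph{good} if:
\begin{enumerate}
\item[(a)] $\frac12\rho M_s\le\mathrm{tr}\,\Xi_i\le\frac32\rho M_s$ for every missing color $i$;
\item[(b)] when $s\le k-1$, also $\norm{\Xi_i^{1/2}(A_{ij}-p_sJ)\Xi_j^{1/2}}\le3\eps\rho M_{s+1}$ for all distinct missing colors $i,j$.
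\end{enumerate}
Let $\mathcal E_v$ be the event that every clique of size at most $k$ containing $v$ is good. It depends only on the values of $\xi$ on the neighbors of $v$.
\end{definition}

\begin{lemma}\label{lem:good}
Let $\lambda\in(0,1)$, and suppose that $\mu:=\frac3{d-k+1}+6\eps\le\frac\lambda k$. If every $\mathcal E_v$ holds, then the $k$-complex of $Y[\xi]$ is a two-sided $\lambda$-expander containing all vertices of $Y[\xi]$. Its maximum degree is at most $\frac32\rho\Delta$.
\end{lemma}

\begin{proof}
The degree bound is (a) for single vertices. Also by (a), every nonempty clique of $Y[\xi]$ with at most $k$ vertices has a common neighbor, so it extends to a $(k+1)$-clique.

Let $F$ be a clique of $Y$ of size $1\le s\le k-1$, whether or not its vertices were sampled. Let $L_F$ be the subgraph of $Y[\xi]$ induced on the copies of its common neighbors, and let $A$ be its adjacency matrix. Split $A-p_sJ$ into blocks according to the $d-s+1$ missing colors. By (a), the diagonal blocks have norm at most $\frac32\rho M_{s+1}$. The off-diagonal blocks have the same norms as the matrices in (b). Hence
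\[
\norm{A-p_sJ}\le\big(\tfrac32+3\eps(d-s)\big)\rho M_{s+1}.
\]
By (a) for the cliques $F\cup\{v\}$, every degree in $L_F$ is at least $\frac12(d-s)\rho M_{s+1}$. Fact~\ref{fact:rankone} now bounds the nontrivial eigenvalues of $L_F$ in absolute value by $3/(d-s)+6\eps\le\mu$. In particular, $L_F$ is connected.

The graph $Y[\xi]$ is connected too. It is covered by the connected graphs $L_{\{v\}}$, for $v\in V(Y)$. If $u$ and $v$ are adjacent, then $L_{\{u\}}$ and $L_{\{v\}}$ intersect, by (a) for $\{u,v\}$. And $Y$ is connected.

The link graph of a nonempty face of the $k$-complex is a reweighting of some $L_F$. For a face with $k-1$ vertices, all the weights are $1$. So all link graphs are connected, and the deepest ones have nontrivial eigenvalues in $[-\mu,\mu]$. Applying Theorem~\ref{thm:trickle} $k-1$ times places all nontrivial eigenvalues in $[-\mu,\frac{\mu}{1-(k-1)\mu}]\subseteq[-\lambda,\lambda]$.
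\end{proof}

\subsection{The local condition is likely}

Sampling the rows and then the columns of a matrix is a standard device; compare \cite{RV07}.

\begin{lemma}\label{lem:likely}
If $\eps\le\frac14$ and the $\xi_v$ are independent $\mathrm{Poisson}(\rho)$ variables, then each $\mathcal E_v$ fails with probability at most $\Delta^{k+2}e^{-\eps^2\rho M_k}$.
\end{lemma}

\begin{proof}
Fix a clique $F$ of size $s\le k$. For one color, (a) fails with probability at most $2e^{-\rho M_s/10}\le2e^{-\eps^2\rho M_k}$.

For (b), put $M=M_s$, $D=M_{s+1}$, $B=A_{ij}-p_sJ$ and $u=\eps^2\rho D$. Then $\norm B\le\eps D$. The entries of $B$ lie in $[-1,1]$, and its rows and columns have squared norm at most $D$. Apply Lemma~\ref{lem:chernoff} to the outer products of the rows of $B$, and then with $1\times1$ matrices to the squared entries of each column. With probability at least $1-2Me^{-u}$,
\[
\norm{\Xi_i^{1/2}B}^2\le2\rho\eps^2D^2+Du,
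\]
and every column of $\Xi_i^{1/2}B$ has squared norm at most $2\rho D+u$.

Condition on such a $\Xi_i$. Since $\Xi_j$ is independent of it, we may apply Lemma~\ref{lem:chernoff} to the outer products of the columns of $\Xi_i^{1/2}B$. Except with probability $Me^{-u}$,
\[
\norm{\Xi_i^{1/2}B\,\Xi_j^{1/2}}^2\le2\rho(2\rho\eps^2D^2+Du)+(2\rho D+u)u=(8+\eps^2)\eps^2\rho^2D^2\le(3\eps\rho D)^2 .
\]
As $D\ge M_k$, the clique $F$ fails to be good with probability at most
\[
\big(2d+\tfrac32d^2M_1\big)e^{-\eps^2\rho M_k}\le\Delta^2e^{-\eps^2\rho M_k}.
\]
At most $(\Delta+1)^{k-1}\le\Delta^k$ cliques of size at most $k$ contain $v$, and a union bound finishes the proof.
\end{proof}

\section{$k$-dimensional expansion of the random pattern complex}\label{sec:wrap}

Given $k$ and $\lambda$, set $d=k+\lceil6k/\lambda\rceil$ and $\eps=\lambda/(12k)$, so that $\mu\le\lambda/k$ in Lemma~\ref{lem:good}. Take $q$ odd and large enough that $\eps_q\le\eps$. Then every $Y_r$ is an $\eps$-host.

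\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y=Y_r$, where $r$ is the largest index for which the rate $\rho=n/|V(Y)|$ satisfies
\[
\eps^2\rho M_k\ge4\log n .
\]
Consecutive hosts have sizes within a constant factor, so $\rho=O(\log n/M_k)$.

Independent $\mathrm{Poisson}(\rho)$ multiplicities sum to $n$ with probability at least $1/(e\sqrt n)$. Conditioned on this sum, $Y[\xi]$ is distributed as $\RR_n(Y)$, up to the labels of the vertices. By Lemma~\ref{lem:likely}, the conditional probability that some $\mathcal E_v$ fails is at most
\begin{equation}\label{eq:fail}
e\sqrt n\cdot|V(Y)|\cdot\Delta^{k+2}n^{-4}.
\end{equation}
Here $\Delta$ is constant and $|V(Y)|\le n$ for large $n$, so \eqref{eq:fail} is at most $n^{-2}$ for large $n$. Lemma~\ref{lem:good} gives the expansion, and it gives maximum degree at most $\frac32\rho\Delta=O(\log n)$.

For the second statement, let $Y$ be the product of $Y_r$ with $\lceil3\log\log n\rceil$ copies of $Y_1$, and choose $r$ by the same rule using the parameters of this product. Now $M_k\ge\log^3n$ and $\Delta\le(\log n)^{O(1)}$. So $\rho=O(1/\log^2n)$, which gives $|V(Y)|\ge n\log n$. The choice of $r$ also gives $|V(Y)|\le nM_k\le n(\log n)^{O(1)}$. Thus \eqref{eq:fail} is still at most $n^{-2}$ for large $n$, and the degree is at most $\frac32\rho\Delta\le(\log n)^{O(1)}$.
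\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Lemma~\ref{lem:host}, we may enlarge $q$ so that $\eps^2\rho M_k\ge(k+6)\log\Delta$. Let $Y=Y_r$ for any $r$, and let $N=|V(Y)|$. By Lemma~\ref{lem:likely}, each $\mathcal E_v$ fails with probability at most $\Delta^{-4}$, and it shares variables with at most $\Delta^2$ of the others. Theorem~\ref{thm:lll} applies with $x=2\Delta^{-4}$. Since $\rho\Delta\ge1$, it gives
\[
\Pr[\text{every }\mathcal E_v\text{ holds}]\ge(1-x)^N\ge e^{-4N/\Delta^4}\ge e^{-\rho N/2}.
\]
It also finds such an outcome with $O(N)$ expected resamplings. The host itself can be built in polynomial time by listing all configurations.

Condition on all the events $\mathcal E_v$. Lemma~\ref{lem:good} gives a two-sided $\lambda$-expander of degree at most $\frac32\rho\Delta$. Summing (a) over all single vertices counts every sampled point $\Delta$ times, so $\frac12\rho N\le n\le\frac32\rho N$. Since $\rho\le1$, any given $\xi$ has unconditioned probability $e^{-\rho N}\prod_v\rho^{\xi_v}/\xi_v!\le e^{-\rho N}$. Its conditional probability is therefore at most $e^{-\rho N/2}\le e^{-n/3}$.
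\end{proof}

\begin{remark}[Every number of vertices]
Given a large $n$, take the largest $r$ with $\rho=n/|V(Y_r)|\ge2$. Choose multiplicities in $\{\lfloor\rho\rfloor,\lceil\rho\rceil\}$ that sum to $n$. They all lie in $[\rho/2,3\rho/2]$, so (a) and (b) hold automatically. Since $\rho$ is bounded, Lemma~\ref{lem:good} gives an explicit $k$-dimensional two-sided $\lambda$-expander of bounded degree on exactly $n$ vertices.
\end{remark}

\end{document}
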